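\documentclass[a4paper,UKenglish]{lipics-v2021}
\usepackage{amsmath,amssymb}
\nolinenumbers
\hideLIPIcs

\newcommand\Oh{\mathcal{O}}
\newcommand\E{\mathbb{E}}
\newcommand\ac{\mathop{\mathsf{ac}}}

\title{Construction of Smallest Grammars within a~Sublogarithmic Factor}
\author{Claude}{}{}{}{}
\date{Autonomous unpublished manuscript}
\authorrunning{Claude}
\Copyright{Claude}
\ccsdesc[500]{Theory of computation~Data compression}
\keywords{smallest grammar, partitioning sets, recompression, addition chains}

\begin{document}
\maketitle

\begin{abstract}
The smallest grammar problem asks for a smallest context-free grammar that generates exactly one given string of length $n$. Since 2002, the best approximation ratio for it has been $\Oh(\log\frac{n}{g})$, where $g$ is the optimal size. In this paper we improve this ratio using a hierarchy of partitioning sets. For run-length grammars, we give a deterministic polynomial algorithm with ratio $\Oh(\log\log\frac{n}{g})$. For ordinary grammars, we obtain the ratio $\Oh(\log\frac{n}{g}/\log\log\frac{n}{g})$ on all strings and $\Oh(\log\log n)$ on strings in which the exponents of all powers are polylogarithmic. It is known that a ratio $o(\log n/\log\log n)$ would improve on Yao's approximation of addition chains from 1976. We prove that this is essentially the only obstacle: any $\alpha$-approximation of addition chains yields an $\Oh(\alpha+\log\log n)$-approximation of the smallest grammar.
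\end{abstract}

\section{Introduction}

There are two common ways to make a text index small. One can keep the text and sample its positions, or one can replace the text with a compressed representation, most often a grammar. Locally consistent parsings~\cite{CV,Jez,MSU} serve both purposes, and their modern forms, partitioning sets~\cite{BGP} and synchronizing sets~\cite{EK,KK}, have led to optimal results on the first. In particular, Kosolobov and Sivukhin~\cite{KS} combined deterministic coin tossing with recompression to build partitioning sets of optimal size in small space, and derived from them sparse suffix trees and LCE indexes. For the second purpose, parsings have been known to give only grammars that may be logarithmically larger than necessary. In this paper we show that the same kind of sets can do much better.

A \emph{straight-line program} (\emph{SLP}) is an acyclic grammar that has one rule $A\to BC$ for each variable $A$ and, thus, generates a single string. A \emph{run-length SLP} (\emph{RLSLP})~\cite{Nish} may also have \emph{power rules} $A\to B^e$ with $e\ge2$. The size of a grammar is its number of rules. Allowing longer right-hand sides and counting their total length changes the optimal size by a const factor only. Given a string of length $n$, the task is to find a grammar whose size is close to the optimal size $g$. Throughout, $\log x$ stands for $\max\{1,\log_2x\}$.

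For SLPs, Charikar et al.~\cite{Char} proved that the problem is APX-hard. They and, independently, Rytter~\cite{Rytter} achieved the ratio $\Oh(\log\frac{n}{g})$. Other algorithms with the same ratio were found by Sakamoto~\cite{Sak} and Je\.z~\cite{Jez}, but, to our knowledge, the ratio itself has never been improved. Charikar et al.\ also pointed out a barrier. The smallest SLP for $a^{e_1}\#_1a^{e_2}\#_2\cdots a^{e_m}$ has, up to a constant factor, the size of the shortest addition chain containing $e_1,\ldots,e_m$. The best known ratio for the latter problem is the $\Oh(\log n/\log\log n)$ of Yao~\cite{Yao}, even if the numbers are written in unary. It remained open whether grammars can be approximated as well as addition chains.

For RLSLPs, this barrier disappears. The problem is still NP-hard~\cite{KIKB} and the best known ratio is still $\Oh(\log\frac{n}{g})$; see, e.g., \cite{KNP}. There is a second barrier here. The usual analyses compare the output with the size of the LZ77 parsing or with a smaller measure, whereas the smallest RLSLP can exceed the LZ77 size by a factor $\Omega(\log n/\log\log n)$~\cite{BGGP}. A substantially better ratio therefore needs a different lower bound on $g$.

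We pass the second barrier and meet the first one. Our results are listed in Table~\ref{tbl}. Its last row shows that the smallest grammar problem and the addition chain problem are equally hard to approximate, up to constant factors, a polynomial change of $n$, and an additive $\Oh(\log\log n)$. All algorithms are deterministic and run in polynomial time; the degree of the polynomial is high and we do not try to reduce it. It remains open whether the term $\log\log n$ can be replaced with a constant.

\begin{table}[t]
\caption{Approximation ratios achievable in polynomial time.}\label{tbl}
\centering
\begin{tabular}{l|c|c|c}\hline
Grammar & Previously & This paper & Theorem\\\hline
RLSLP & $\Oh(\log\frac{n}{g})$ & $\Oh(\log\log\frac{n}{g})$ & \ref{thm:rl}\\\hline
SLP & $\Oh(\log\frac{n}{g})$ & $\Oh(\log\frac{n}{g}/\log\log\frac{n}{g})$ & \ref{thm:slp}\\\hline
SLP, exponents at most $\log^{\Oh(1)}n$ & $\Oh(\log\frac{n}{g})$ & $\Oh(\log\log n)$ & \ref{thm:slp}\\\hline
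SLP, given ratio $\alpha$ for addition chains & $\Oh(\log\frac{n}{g})$ & $\Oh(\alpha+\log\log\frac{n}{g})$ & \ref{thm:red}\\\hline
\end{tabular}
\end{table}

\subparagraph{Techniques.}
A locally consistent parsing of a concatenation $UV$ creates new phrases around the junction on each of its $\Theta(\log n)$ levels. This is where the logarithm is lost, since an optimal grammar pays for the junction once. We do not keep these phrases. Instead, we describe the neighbourhood of a junction by two \emph{staircases}, which are sequences of pieces cut at higher and higher levels as one moves away from it. Decompositions of this shape are standard in dynamic strings and LCE queries~\cite{GKKLS,I,MSU}. Our main observation is that the staircase at the end of $UV$ is a splice of the staircases at the ends of $U$ and $V$, with $\Oh(1)$ changes on average. Hence all staircases of a grammar of size $g$ contain only $\Oh(g)$ distinct pieces, which is the new lower bound. Since a staircase has $\Oh(\log n)$ levels, a balanced tree over the levels stores a splice in $\Oh(\log\log n)$ rules.

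The junctions of the optimal grammar are unknown to the algorithm. However, every leftmost occurrence of a substring touches one of them~\cite{Rytter} (this is the idea behind string attractors~\cite{KP}). This locates each junction that we need up to an error, and the levels on which the error matters turn out to be dispensable.

As in~\cite{KS}, the parsing must be free of the $\log^*n$ overhead of coin tossing. A bound on the total size of each set is not enough for us, because the sets must be sparse around the unknown junctions. We use restricted recompression~\cite{KRRW}, a variant of Je\.z's technique~\cite{Jez}, and obtain a small distribution of parsings that is sparse in every window by the linear programming method of Koller and Megiddo~\cite{KM}.

Section~\ref{sec:def} defines the hierarchies, states the main theorem, and derives its applications. Section~\ref{sec:ref} constructs the hierarchies. Section~\ref{sec:stairs} describes the grammar and Section~\ref{sec:count} bounds its size. Section~\ref{sec:chains} treats its power rules.

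\section{Partitioning Hierarchies with Applications}\label{sec:def}

Fix a string $s=s[0]\cdots s[n{-}1]$ with $n\ge2$. The integers in $[0..n]$ are called \emph{boundaries}. The \emph{fragment} $s[p..q)$ consists of the letters between the boundaries $p$ and $q$, and it \emph{touches} the boundaries $p,p+1,\ldots,q$. A string is \emph{primitive} if it is not a power of a shorter string. Two strings are \emph{conjugate} if one is a cyclic shift of the other. An \emph{addition chain} is a finite set of positive integers that contains $1$ and in which every other element is the sum of two, possibly equal, elements. Denote by $\ac(E)$ the smallest size of an addition chain containing $E$. Note that $\ac(E)\ge\log\max E$.

Put $\lambda_\ell=(257/256)^\ell$ and $\alpha_\ell=\lfloor256\lambda_\ell\rfloor$. Consider sets $[0..n]=S_0\supseteq S_1\supseteq\cdots\supseteq S_H\supseteq\{0,n\}$. The fragments between consecutive elements of $S_\ell$ are the \emph{phrases} of $S_\ell$. Such a phrase is \emph{short} if its length is at most $\lambda_\ell$. The sets form a \emph{partitioning hierarchy} of height $H$ if, for all $\ell$:
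\begin{enumerate}
\item[(a)] for $i,j\in[\alpha_\ell..n{-}\alpha_\ell]$ with $s[i{-}\alpha_\ell..i{+}\alpha_\ell)=s[j{-}\alpha_\ell..j{+}\alpha_\ell)$, we have $i\in S_\ell$ iff $j\in S_\ell$;
\item[(b)] every phrase of $S_{\ell+1}$ is a phrase of $S_\ell$, or consists of two short phrases of $S_\ell$, or consists of several equal short phrases of $S_\ell$.
\end{enumerate}
A probability distribution on hierarchies is \emph{sparse} if
\begin{enumerate}
\item[(c)] $\E\,|S_\ell\cap I|^3\le2(2|I|/\lambda_\ell+4)^3$, for every $\ell$ and every interval $I$ of boundaries.
\end{enumerate}
Properties (a) and (b) are close to the consistency and density of partitioning sets in~\cite{BGP,KS}. Property (c) is a local version of the optimal size bound.

\begin{lemma}\label{lem:hier}
For any $H=\Oh(\log n)$, one can construct in $n^{\Oh(1)}$ time a sparse distribution supported on $n^{\Oh(1)}$ partitioning hierarchies of height $H$.
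\end{lemma}

The lemma is proved in Section~\ref{sec:ref}. With its help we shall prove the following main theorem.

\begin{theorem}\label{thm:main}
Given $s$, one can construct in $n^{\Oh(1)}$ time a list of RLSLPs generating $s$ such that, for every RLSLP $G$ of size $g\le n$ generating $s$, some member $G^*$ of the list has the following properties:
\begin{enumerate}
\item[(i)] the size of $G^*$ is $\Oh(g\log\log\frac{n}{g})$;
\item[(ii)] $G^*$ has $\Oh(g)$ power rules and their exponents sum to $\Oh(n)$;
\item[(iii)] if $G$ is an SLP, then $\sum_u\ac(E_u)=\Oh(g)$, where $u$ ranges over the strings generated by the symbols $B$ in the power rules $A\to B^e$ of $G^*$, and $E_u$ is the set of exponents used with $u$.
\end{enumerate}
\end{theorem}

\subparagraph{Run-length grammars.}
Choosing the smallest member of the list gives the first application.

\begin{theorem}\label{thm:rl}
For any string of length $n$ whose smallest RLSLP has size $g$, one can construct in $n^{\Oh(1)}$ time an RLSLP of size $\Oh(g\log\log\frac{n}{g})$.
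\end{theorem}

\subparagraph{Ordinary grammars.}
Given an addition chain containing $E_u$, we can replace all power rules for $u$ with ordinary ones: an element $e=e'+e''$ gives the rule $U_e\to U_{e'}U_{e''}$, where $U_1$ generates $u$. We do this for every $u$ and every member of the list, and we return the smallest result. Properties (i) and (iii) imply the following.

\begin{theorem}\label{thm:red}
Suppose that, for any nonempty $E\subseteq[1..n]$, one can find in $n^{\Oh(1)}$ time an addition chain of size at most $\alpha(n)\ac(E)$ containing $E$. Then, for any string of length $n$ whose smallest SLP has size $g$, one can construct in $n^{\Oh(1)}$ time an SLP of size $\Oh(g\,(\alpha(n)+\log\log\frac{n}{g}))$.
\end{theorem}

Denote $\varphi(x)=\log x/\log\log x$. Yao's algorithm~\cite{Yao} finds in polynomial time an addition chain of size $\Oh(\log\max E+\sum_{e\in E}\varphi(e))$ containing $E$. Let us use it for the sets $E_u$. By (iii), the terms $\log\max E_u$ sum to $\Oh(g)$. Since $\varphi(e)=\Oh(\varphi(\frac{n}{g})+\frac{eg}{n})$, property (ii) bounds the sum of all terms $\varphi(e)$ by $\Oh(g\varphi(\frac{n}{g}))$. If all exponents are at most $p$, it also bounds this sum by $\Oh(g\varphi(p))$. This proves the next theorem.

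\begin{theorem}\label{thm:slp}
For any string of length $n$ whose smallest SLP has size $g$, one can construct in $n^{\Oh(1)}$ time an SLP of size $\Oh(g\log\frac{n}{g}/\log\log\frac{n}{g})$. If the string contains no power $u^e$ with $e>p$, then the size is also $\Oh(g\,(\log\log\frac{n}{g}+\log p/\log\log p))$.
\end{theorem}

\section{Refinement of Partitioning Sets}\label{sec:ref}

In this section we prove Lemma~\ref{lem:hier}. The set $S_{\ell+1}$ is obtained from $S_\ell$ by the following rule.

\medskip\noindent\textbf{Refinement rule.}
\emph{With probability $\frac12$, remove every boundary that separates two equal short phrases. Otherwise, assign pairwise independent uniform bits to the distinct strings that are short phrases, and remove every boundary that has a short phrase with bit $0$ on its left and a short phrase with bit $1$ on its right.}
\medskip

To obtain the bits, number the strings by distinct integers from $[1..n]$ and take the inner products modulo~$2$ of their binary representations with one random vector. Thus, the rule has $\Oh(n)$ outcomes.

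Every outcome satisfies (b), since the second alternative never removes both ends of a phrase. Property (a) follows by induction. Whether $i$ belongs to $S_{\ell+1}$ is determined by the letters and the elements of $S_\ell$ within distance $\lfloor\lambda_\ell\rfloor$ of $i$, and $\alpha_{\ell+1}=\lfloor257\lambda_\ell\rfloor\ge\alpha_\ell+\lfloor\lambda_\ell\rfloor$.

For (c), fix $I$ and denote $Y_\ell=|S_\ell\cap I|$ and $M_\ell=2|I|/\lambda_\ell+4$. Clearly, $Y_0\le M_0$. At most $|I|/\lambda_\ell+1$ boundaries of $I$ start a phrase that is not short, and at most as many end such a phrase. Taking $0$ and $n$ into account, all but at most $M_\ell$ elements of $S_\ell\cap I$ separate two short phrases. Each of these is removed with probability at least $\frac18$. Since $Y_{\ell+1}\le Y_\ell$ and $3Y_\ell^2M_\ell\le2Y_\ell^3+M_\ell^3$, we obtain
\[
\E[Y_{\ell+1}^3\mid S_\ell]\le Y_\ell^2\cdot\frac{7Y_\ell+M_\ell}{8}\le\frac{23}{24}Y_\ell^3+\frac1{24}M_\ell^3 .
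\]
Hence $\E Y_\ell^3\le2M_\ell^3$ implies $\E Y_{\ell+1}^3\le\frac{47}{24}M_\ell^3\le\frac{47}{24}(\frac{257}{256})^3M_{\ell+1}^3\le2M_{\ell+1}^3$.

It remains to keep the support small. Suppose that we have a sparse distribution on $\Oh(n^2H)$ hierarchies of height $\ell$. Extend each of them by all outcomes of the rule. We have just shown that some distribution on these $\Oh(n^3H)$ candidates satisfies (c) on the levels $0,\ldots,\ell+1$. Property (c) is a system of $\Oh(n^2H)$ linear inequalities in the probabilities of the candidates, with coefficients of $\Oh(\log n)$ bits. Linear programming finds a basic feasible solution in polynomial time, and such a solution has $\Oh(n^2H)$ nonzero probabilities. Repeating this step $H$ times proves the lemma.

\section{Staircases}\label{sec:stairs}

Put $\Theta=2^{12}$. In this section we fix a hierarchy of height $H\ge2$ and a real number $\theta\in[\Theta,2\Theta]$, and we build one RLSLP for $s$ in polynomial time. The list of Theorem~\ref{thm:main} consists of these grammars for all $H\ge2$ with $\lambda_{H-2}\le n$, all hierarchies given by Lemma~\ref{lem:hier}, and all $\theta$. The construction depends on $\theta$ only through comparisons of the numbers $\theta\lambda_\ell$ with integers from $[0..n]$, so polynomially many values of $\theta$ cover all cases.

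\subparagraph{Aligned fragments.}
The \emph{level} of a boundary is the largest $\ell$ such that $S_\ell$ contains it. The \emph{rank} of a fragment of length at least $2$ is the largest level of a boundary strictly inside it. A fragment of rank $h$ is \emph{aligned} if $h<H$ and both its ends belong to $S_h$. In particular, every phrase of length at least $2$ is aligned. An aligned fragment of rank $h$ lies within one phrase of $S_{h+1}$. By (b), it consists of two short phrases of $S_h$ or of several equal short phrases.

An aligned fragment of rank $h$ is \emph{long} if its length exceeds $2^{10}\lambda_h$. It is then a power $u^e$ of a short phrase $u$ of $S_h$, and we call $u$ its \emph{base}.

\begin{lemma}\label{lem:base}
A base is primitive, and it is either a letter or an aligned fragment that is not long. Conjugate bases are equal.
\end{lemma}
\begin{proof}
Let $X=s[p..p')$ be long, with rank $h$ and base $u$. Let $u$ be a power of a primitive string of length $\pi$. Choose $q\in S_h$ with $p+\alpha_h\le q<p+\alpha_h+|u|$. The neighbourhoods of radius $\alpha_h$ of $q$ and $q+\pi$ lie in $X$ and are equal. By (a), $q+\pi\in S_h$, so $\pi=|u|$. Thus $u$ is primitive. If $|u|\ge2$, then $u$ is aligned, being a phrase, and it is not long, since long fragments are powers.

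Let $X'$ be long, with rank $h'\ge h$ and a base $u'$ conjugate to $u$. Choose $q'\in S_{h'}\subseteq S_h$ in $X'$ at distance at least $\alpha_{h'}$ from both its ends. Since $|X|\ge2\alpha_h+|u|$, the string $s[q'{-}\alpha_h..q'{+}\alpha_h)$ occurs in $X$, around some boundary $q$. By (a), $q\in S_h$. Hence $u=s[q..q{+}|u|)=s[q'..q'{+}|u|)=u'$.
\end{proof}

\subparagraph{Centers.}
A nonempty fragment is \emph{leftmost} if its string does not occur further to the left. Using the greedy algorithm for stabbing intervals, we find a smallest set of boundaries such that every leftmost fragment touches one of them. These boundaries, together with $0$ and $n$, are the \emph{centers}. Put $r(0)=r(n)=0$. For any other center $c$, let $r(c)$ be the smallest length of a leftmost fragment touching $c$. Let $\ell_c$ be the smallest $\ell\ge0$ such that $r(c)\le2^{11}\lambda_\ell$. The centers with $\ell_c\ge H$ are discarded. None of this depends on the hierarchy or on $\theta$.

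For a center $c$ and a boundary $p$ with $|p-c|<\theta\lambda_H$, define the \emph{zone} of $p$ as
\[
\zeta_c(p)=\min\{\ell\ge\ell_c\colon|p-c|<\theta\lambda_{\ell+1}\}.
\]
We call $p$ a \emph{step} of $c$ if $p\in S_{\zeta_c(p)}$. The fragments between consecutive steps are the \emph{pieces} of $c$. The next two lemmas show that pieces can be defined in terms of each other.

\begin{lemma}\label{lem:aligned}
Every piece of length at least $2$ is aligned.
\end{lemma}
\begin{proof}
Let $h$ be the rank of a piece of $c$, and let $q$ be a boundary of level $h$ strictly inside it. Since $q$ is not a step, $h<\zeta_c(q)<H$. Suppose that an end $p$ of the piece is not in $S_h$. Since $p$ is a step, $\zeta_c(p)<h$. Therefore, all boundaries of zone $h$ on one side of $c$ lie strictly between $q$ and $p$. There are at least $\lfloor\theta\lambda_{h+1}-\theta\lambda_h\rfloor\ge\lfloor16\lambda_h\rfloor$ of them. No boundary from $q$ to $p$ has level greater than $h$, so they all lie inside one phrase of $S_{h+1}$. This phrase has $q\in S_h$ strictly inside and, by (b), consists of short phrases of $S_h$. Hence one of the boundaries of zone $h$ between $q$ and $p$ belongs to $S_h$. It is a step strictly inside the piece, a contradiction.
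\end{proof}

\begin{lemma}\label{lem:split}
If an aligned fragment $X$ is not long, then its string is a concatenation of at least two consecutive pieces of some center.
\end{lemma}
\begin{proof}
Let $X=s[p..p')$ have rank $h$. We first find a center $c$ with $\ell_c\le h$ and a copy of $X$ within distance $2^{11}\lambda_h$ of $c$ such that both ends of the copy and some boundary strictly inside it belong to $S_h$. If $p<\alpha_h$ or $p'>n-\alpha_h$, take $X$ itself and $c=0$ or $c=n$, respectively. Otherwise, consider the leftmost occurrence of $s[p{-}\alpha_h..p'{+}\alpha_h)$. Its length is at most $2^{11}\lambda_h$ and it touches a center $c$, so $\ell_c\le h$. By (a), the copy of $X$ in its middle has the required boundaries in $S_h$.

As $2^{11}\lambda_h<\theta\lambda_{h+1}$, all boundaries of the copy have zones at most $h$. Thus, those of them that belong to $S_h$ are steps of $c$.
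\end{proof}

\subparagraph{Arrays.}
For a boundary $q$ and $\ell\in[0..H)$, denote
\[
K_\ell(q)=\{p\in S_\ell\colon\theta\lambda_\ell\le q-p<\theta\lambda_{\ell+1}\}.
\]
Consider a family $K=(K_0,\ldots,K_{H-1})$ in which each $K_\ell$ is either $K_\ell(q)$ or empty. Its \emph{array} has $2H$ entries, each of which is a possibly empty sequence of strings. Entry $2\ell$ lists the strings between consecutive elements of $K_\ell$. Entry $2\ell+1$, called a \emph{bridge}, holds the single string between $\min K_\ell$ and the nearest smaller element of $\bigcup K$; it is empty if one of these boundaries does not exist. Arrays record strings only, not their positions. We pad them with empty entries to a length that is a power of two. A \emph{block} of an array is a dyadic interval of indices together with the entries in it.

The \emph{left array} of a center $c$ is the array of the family with $K_\ell=K_\ell(c)$ for $\ell>\ell_c$ and $K_\ell=\emptyset$ for $\ell\le\ell_c$. The \emph{right array} is defined symmetrically. The pieces of $c$ that are in neither array are consecutive, and their sequence is the \emph{core} of $c$. The core has at most one more piece than $c$ has steps of zone $\ell_c$.

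The \emph{weight} of a sequence of $k$ strings is $(k+1)^2$. Let $N$ be the sum of $|S_H|$, the weights of all cores, and the weights of all distinct nonempty entries in the arrays of centers. Let $D$ be the number of distinct nonempty blocks in these arrays. Left and right arrays are counted separately.

\begin{lemma}\label{lem:grammar}
One can construct in polynomial time an RLSLP for $s$ of size $\Oh(N\log H+D)$. It has at most $N$ power rules. Each of them generates, from its base, a long aligned fragment that is a piece or a phrase of $S_H$.
\end{lemma}
\begin{proof}
Call a string a \emph{word} if it is a piece, a phrase of $S_H$, or the base of a long fragment of one of these two kinds. To be definite, we first fix one occurrence of each distinct piece and phrase and take the bases of these occurrences only. If a string is among these bases, we use its occurrence as a base instead. There are at most $2N$ words. By Lemmas~\ref{lem:base} and~\ref{lem:aligned}, each word is a letter or its fixed occurrence is aligned. The grammar has a symbol for each word and the following auxiliary variables.
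\begin{itemize}
\item For every core and every distinct entry, it has a variable for each contiguous subsequence, defined by appending one word to a shorter subsequence. This takes $\Oh(N)$ rules.
\item For every distinct nonempty block of at least two entries, it has a variable that concatenates the two halves of the block in the order of the text. This takes at most $D$ rules.
\item The start variable concatenates the phrases of $S_H$. This takes at most $N$ rules.
\end{itemize}
Empty parts and rules with one symbol are eliminated in the usual way.

Any sequence of consecutive pieces of a center splits into at most two parts of entries, at most one part of the core, and $\Oh(\log H)$ blocks. By Lemma~\ref{lem:split}, a word whose occurrence is not long is such a sequence, so it is defined with $\Oh(\log H)$ rules. A word whose occurrence is long is defined by one power rule from its base. In both cases the definition refers only to strictly shorter words and to auxiliary variables built from them. Hence the grammar is acyclic.
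\end{proof}

\section{Comparison with an Unknown Grammar}\label{sec:count}

Fix an RLSLP $G$ of size $g\le n$ for $s$. We may assume that all its variables are used. Let $H$ be the smallest integer such that $H\ge2$ and $\lambda_H\ge n/g$. Then $\lambda_H=\Oh(n/g)$ and $\log H=\Oh(\log\log\frac{n}{g})$. From now on, the hierarchy is drawn from the distribution of Lemma~\ref{lem:hier} and, independently, $\theta$ is uniform in $[\Theta,2\Theta]$. Our goal is the following lemma.

\begin{lemma}\label{lem:count}
$\E N=\Oh(g)$ and $\E D=\Oh(g\log H)$.
\end{lemma}

We start with Rytter's factorization~\cite{Rytter}, adapted to power rules.

\begin{lemma}\label{lem:break}
There are at most $g+2$ boundaries, called \emph{breakpoints} and including $0$ and $n$, such that every leftmost fragment touches one of them. Further, there is a list $\mathcal L$ of $\Oh(g)$ substrings of $s$ in which every member is a letter, a concatenation of two earlier members, or a power of an earlier member. The list contains the strings of all variables of $G$ and all nonempty strings $s[0..b)$ and $s[b..n)$, for breakpoints $b$. If $G$ is an SLP, powers are not needed.
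\end{lemma}
\begin{proof}
Traverse the derivation tree from left to right and expand each variable only at its first visit. For a rule $A\to B^e$, let the children be $B$ and a leaf $B^{e-1}$. The resulting binary tree has at most $g+1$ leaves. They partition $s$, and we take their ends as breakpoints. Every leaf is a letter or has an occurrence further to the left, so no leftmost fragment lies strictly inside a leaf. The list consists of the letters, the strings of the variables, the leaves $B^{e-1}$, and the concatenations of all prefixes and all suffixes of the sequence of leaves.
\end{proof}

It follows that there are $\Oh(g)$ centers. Moreover, for every center $c$, there is a breakpoint $b_c$ such that
\begin{equation}\label{eq:near}
|b_c-c|\le r(c)\le2^{11}\lambda_{\ell_c}.
\end{equation}

Denote by $Y_\ell(q)$ the number of elements of $S_\ell$ within distance $4\Theta\lambda_\ell$ of a boundary $q$. It does not depend on $\theta$, and $|K_\ell(q)|\le Y_\ell(q)$. By (c), for any fixed $q$ and $\ell$,
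\begin{equation}\label{eq:moment}
\E(Y_\ell(q)+1)^3=\Oh(1).
\end{equation}
The next lemma shows that a small shift of $q$ hardly changes the sets $K_\ell(q)$. This is the reason for making $\theta$ random.

\begin{lemma}\label{lem:shift}
Fix boundaries $q$ and $q'$ and put $d=|q-q'|$. The sum of $(|K_\ell(q)|+1)^2$ over all $\ell$ such that $d\le2^{11}\lambda_\ell$ and $K_\ell(q)\ne K_\ell(q')$ has expectation $\Oh(1)$.
\end{lemma}
\begin{proof}
Fix $\ell$ with $d\le2^{11}\lambda_\ell$ and fix the hierarchy. All elements of both sets are among the $Y=Y_\ell(q)$ boundaries counted by $Y_\ell(q)$. Such a boundary $p$ belongs to exactly one of the sets only if $\theta\lambda_\ell$ or $\theta\lambda_{\ell+1}$ lies between $q-p$ and $q'-p$. This has probability at most $2d/(\Theta\lambda_\ell)$. By~\eqref{eq:moment}, the expected contribution of $\ell$ is at most $\frac{2d}{\Theta\lambda_\ell}\E[Y(Y+1)^2]=\Oh(d/\lambda_\ell)$. These bounds form a geometric series whose first term is $\Oh(1)$.
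\end{proof}

\subparagraph{Splicing.}
We say that an array $A$ is \emph{spliced} from arrays $A'$ and $A''$ if an index $t$ is chosen and $A$ agrees with $A'$ below $t$ and with $A''$ from $t$ on, except in some \emph{changed} entries. The \emph{cost} of the splice is one plus the total weight of the changed entries of $A$.

Suppose that every array in a sequence is spliced from earlier arrays or the empty array, at total cost $C$. Then the distinct nonempty entries have total weight at most $C$. There are also only $\Oh(C\log H)$ distinct nonempty blocks, since a block of $A$ is a block of $A'$ or $A''$ unless it contains a changed entry or indices on both sides of $t$.

Two simple facts will bound the costs. Here $K$ and $K'$ are families of boundaries as in Section~\ref{sec:stairs}.
\begin{enumerate}
\item[(F1)] If $K'$ is obtained from $K$ by emptying all $K_\ell$ with $\ell\ge t$, then their arrays agree below $2t$, except in at most one bridge.
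\item[(F2)] Let $F=\{\ell\ge t\colon K_\ell\ne K'_\ell\}$. Then, from $2t$ on, the arrays agree except in the entries $2\ell$ and $2\ell+1$ with $\ell\in F$ and in at most $|F|$ other bridges. Hence the differing entries of the array of $K$ have total weight $\Oh(\sum_{\ell\in F}(|K_\ell|+1)^2)$.
\end{enumerate}
In (F1), the exception is the bridge of the last nonempty $K_\ell$ with $\ell<t$. For (F2), suppose that the bridges of some $\ell\ge t$ with $\ell\notin F$ differ. Then $K_\ell\ne\emptyset$, and the first $j>\ell$ such that $K_j\ne\emptyset$ or $j\in F$ exists and belongs to $F$. Different $\ell$ give different $j$.

For a length $m$, denote by $v(m)$ the number of $\ell\in[0..H)$ such that $4\Theta\lambda_{\ell+1}\le m$. Let $W$ be a substring of $s$ with an occurrence that ends at $q$. Define $\mathcal A(W)$ as the array of the family with $K_\ell=K_\ell(q)$ for $\ell<v(|W|)$ and $K_\ell=\emptyset$ otherwise. For $\ell<v(|W|)$, the neighbourhood of radius $\alpha_\ell$ of any $p$ with $\theta\lambda_\ell\le q-p<\theta\lambda_{\ell+1}$ lies within the occurrence. By (a), the array $\mathcal A(W)$ therefore does not depend on the occurrence. It is empty if $|W|\le1$.

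\begin{lemma}\label{lem:splice}
The following splices have expected cost $\Oh(1)$:
\begin{enumerate}
\item $\mathcal A(UV)$ from $\mathcal A(V)$ and $\mathcal A(U)$, for any fixed substring $UV$ of $s$;
\item $\mathcal A(V^e)$ from $\mathcal A(V)$ and the empty array, for any fixed substring $V^e$ of $s$;
\item the left array of a center $c$ from the empty array and $\mathcal A(s[0..b_c))$.
\end{enumerate}
\end{lemma}
\begin{proof}
In each case we choose $t$, splice at the index $2t$, and bound the sum in (F2). By~\eqref{eq:moment}, any $\Oh(1)$ values of $\ell$ chosen independently of the hierarchy and $\theta$ contribute $\Oh(1)$ to its expectation.

1. Fix an occurrence of $UV$ that ends at $q$. Then $V$ ends at $q$ and $U$ ends at $q'=q-|V|$. Put $t=v(|V|)$. Below $2t$ we apply (F1). For $\ell\ge v(|UV|)$, the families of $UV$ and $U$ are both empty. Consider $\ell\in[t..v(|UV|))$, so that $|V|<4\Theta\lambda_{\ell+1}\le|UV|$. Only $\Oh(1)$ such $\ell$ satisfy $\lambda_\ell<|V|$. If $\lambda_\ell\ge|V|$ and $\ell\ge v(|U|)$, then $|U|<4\Theta\lambda_{\ell+1}\le|U|+\lambda_\ell$, which again holds for only $\Oh(1)$ values of $\ell$. For the remaining $\ell$, we compare $K_\ell(q)$ with $K_\ell(q')$ and $|q-q'|\le\lambda_\ell$, so Lemma~\ref{lem:shift} applies.

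2. Fix an occurrence of $V^e$ that ends at $q$, and put $t=v(|V|)$. Below $2t$ we apply (F1). As before, only $\Oh(1)$ values $\ell\ge t$ satisfy $\lambda_\ell<|V|$. Let $\lambda_\ell\ge|V|$ and $\ell<v(|V^e|)$, and suppose that $K_\ell(q)$ contains some $p$. The boundaries $p-i|V|$ with $0\le i|V|\le\lambda_\ell$ have equal neighbourhoods of radius $\alpha_\ell$, all within the occurrence. By (a), they belong to $S_\ell$. Hence $Y=Y_\ell(q)\ge\lambda_\ell/|V|$. The contribution of $\ell$ is thus always at most $\frac{|V|}{\lambda_\ell}Y(Y+1)^2$. By~\eqref{eq:moment}, the expectations of these bounds sum to $\Oh(1)$.

3. Put $t=\ell_c+1$ and $b=b_c$. The left array is empty below $2t$. For $\ell\in[t..v(b))$, we compare $K_\ell(c)$ with $K_\ell(b)$, and Lemma~\ref{lem:shift} applies by~\eqref{eq:near}. For $\ell\ge\max\{t,v(b)\}$, the set $K_\ell(c)$ can be nonempty only if $\Theta\lambda_\ell\le c\le b+2^{11}\lambda_\ell$. Then $2^{11}\lambda_\ell\le b<4\Theta\lambda_{\ell+1}$, which holds for only $\Oh(1)$ values of $\ell$.
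\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:count}]
Consider the arrays $\mathcal A(W)$, for $W\in\mathcal L$ in the order of the list, followed by the left arrays of the centers. By Lemma~\ref{lem:splice}, this sequence is obtained by $\Oh(g)$ splices of total expected cost $\Oh(g)$. Hence the left arrays contribute $\Oh(g)$ to $\E N$ and $\Oh(g\log H)$ to $\E D$. The right arrays are treated symmetrically, with the strings $s[b_c..n)$ in place of $s[0..b_c)$. The core of $c$ has at most $Y_{\ell_c}(c)+1$ pieces, so its expected weight is $\Oh(1)$. Finally, $\E|S_H|=\Oh(n/\lambda_H+1)=\Oh(g)$ by (c).
\end{proof}

\section{Addition Chains}\label{sec:chains}

We keep the setting of Section~\ref{sec:count} and assume that $G$ is an SLP. It remains to show that the exponents in the grammar of Lemma~\ref{lem:grammar} have short addition chains. We first extract chains from $G$ and then show that the exponents are close to sums of their elements.

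Choose one representative from each conjugacy class of primitive strings that contains a string whose $16$th power occurs in $s$. Denote the set of representatives by $\mathcal U$. For $u\in\mathcal U$, call a string \emph{$u$-periodic} if it is a substring of $uuu\cdots$. Let $\sigma_u(W)$ and $\sigma'_u(W)$ be the lengths of the longest $u$-periodic suffix and prefix of $W$, respectively. Since $u$ is primitive, the union of two $u$-periodic fragments that overlap in at least $|u|$ letters is $u$-periodic. We refer to this as the \emph{overlap property}.

\begin{lemma}\label{lem:chains}
We have $|\mathcal U|=\Oh(g)$. There are addition chains $C_u$, for $u\in\mathcal U$, of total size $\Oh(g)$ such that, for each $W\in\mathcal L$, each of the numbers $\sigma_u(W)/|u|$ and $\sigma'_u(W)/|u|$ is within $2$ of an element of $C_u\cup\{0\}$.
\end{lemma}
\begin{proof}
We consider suffixes; prefixes are symmetric. Let $W=W_1W_2$ be a concatenation in $\mathcal L$. Call $u$ \emph{active} at $W$ if $\sigma_u(W)>|W_2|$ and $\sigma_u(W)\ge4|u|$. In this case, give $u$ the \emph{charge} $\min\{1,|W_2|/|u|\}$.

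Let $u\ne u'$ be active at $W$, with $\sigma=\sigma_u(W)\le\sigma_{u'}(W)$. The suffix of length $\sigma$ has periods $|u|$ and $|u'|$. By the theorem of Fine and Wilf~\cite{FW}, a string of length at least $|u|+|u'|$ with these periods also has period $\gcd(|u|,|u'|)$, which would make $u$ and $u'$ conjugate. Hence $|u'|>\sigma-|u|\ge\frac34\sigma$, so that $|u'|>3|u|$ and $|u'|>\frac34|W_2|$. Thus the charges given at $W$ sum to $\Oh(1)$, and all charges sum to $\Oh(g)$.

By the overlap property, if $u$ is active at $W$ and $\sigma_u(W)-|W_2|\ge|u|$, then
\begin{equation}\label{eq:add}
\sigma_u(W)=\sigma_u(W_1)+|W_2|\quad\text{and}\quad\sigma_u(W_2)=|W_2|.
\end{equation}

Let us bound $|\mathcal U|$. For $u\in\mathcal U$, a $u$-periodic fragment of length $16|u|$ is split by some rule of $G$. So some $W\in\mathcal L$ has a $u$-periodic suffix or prefix of length $8|u|$, say a suffix. We descend from $W$ while $\sigma_u(W)\ge4|u|$. If $\sigma_u(W)\le|W_2|$, we pass to $W_2$, which does not change $\sigma_u$. Otherwise, $u$ is active. If $|W_2|\ge|u|$, then $u$ receives the charge $1$ and we stop. If $|W_2|<|u|$, we pass to $W_1$; by~\eqref{eq:add}, $\sigma_u$ drops by $|W_2|$ and $u$ receives $|W_2|/|u|$. Either way, $u$ collects a charge of at least $1$. Hence $|\mathcal U|=\Oh(g)$.

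Now choose $o$ uniformly in $[0,1)$ and put $x_u(W)=\lfloor\sigma_u(W)/|u|-o\rfloor$. We start with $C_u=\{1,2,3\}$, go through $\mathcal L$, and make $C_u$ contain every positive $x_u(W)$. If $u$ is not active at $W$, then $x_u(W)\le3$ or $x_u(W)=x_u(W_2)$, and nothing is added. If $u$ is active, there are three cases.
\begin{itemize}
\item $|W_2|<|u|$. By~\eqref{eq:add}, $x_u(W)-x_u(W_1)$ is $1$ with probability $|W_2|/|u|$ and is $0$ otherwise.
\item $|W_2|\ge|u|$ and $\sigma_u(W)-|W_2|<|u|$. Then $x_u(W)-x_u(W_2)\in\{0,1\}$.
\item $|W_2|\ge|u|$ and $\sigma_u(W)-|W_2|\ge|u|$. By~\eqref{eq:add}, $x_u(W_1)$ and $x_u(W_2)$ are nonnegative and $x_u(W)-x_u(W_1)-x_u(W_2)\in\{0,1,2\}$.
\end{itemize}
In each case, $C_u$ remains an addition chain after we add a number of elements whose expectation is at most twice the charge. Hence some $o$ gives chains of total size $\Oh(g)$.
\end{proof}

\begin{lemma}\label{lem:exponent}
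Let $X$ be a long aligned fragment of rank $h$ that is a piece or a phrase of $S_H$, and let its base be conjugate to $u\in\mathcal U$. Then $|X|/|u|$ is within $\Oh(\lambda_h/|u|)$ of a sum of two elements of $C_u\cup\{0\}$.
\end{lemma}
\begin{proof}
Let $X=s[p..p')$ and let $s[a..a')$ be the maximal $u$-periodic fragment containing $X$. Recall that $|u|\le\lambda_h$. We say that two numbers are \emph{close} if they differ by $\Oh(\lambda_h)$.

Suppose that $a'-p'\ge\alpha_{h+1}$. Then $p'$ and $p'-|u|$ have equal neighbourhoods of radius $\alpha_{h+1}$. The latter boundary is strictly inside $X$, so (a) gives $p'\notin S_{h+1}$. Hence $X$ is not a phrase of $S_H$. It is a piece of some center $c$, and $\ell_c\le\zeta_c(p')\le h$. Therefore $|p'-c|<\theta\lambda_{h+1}$ and, by~\eqref{eq:near}, $p'$ is close to $b=b_c$. Thus, $p'$ is always close to $a'$ or to $b$. Symmetrically, $p$ is close to $a$ or to $b$.

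Suppose that $p$ is close to $a$ and $p'$ is close to $a'$. The lowest node of the derivation tree of $G$ that contains $s[a..a')$ splits this fragment into a suffix of some $W_1\in\mathcal L$ and a prefix of some $W_2\in\mathcal L$. By the overlap property and the maximality of $s[a..a')$, the length of the suffix is either less than $|u|$ or equal to $\sigma_u(W_1)$. The same holds for the prefix and $\sigma'_u(W_2)$. The claim follows from Lemma~\ref{lem:chains}.

Suppose that $p$ is close to $a$ and $p'$ is close to $b$. If $b>a'$, then $p'$ is close to $a'$ and we are in the previous case. If $b<a+|u|$, then $|X|$ is close to $0$. Otherwise, $|X|$ is close to $b-a=\sigma_u(s[0..b))$, and Lemma~\ref{lem:chains} applies. The case when $p$ is close to $b$ and $p'$ is close to $a'$ is symmetric. If both ends are close to $b$, then $|X|$ is close to $0$.
\end{proof}

\begin{lemma}\label{lem:ac}
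In the grammar of Lemma~\ref{lem:grammar}, $\E\sum_u\ac(E_u)=\Oh(g)$.
\end{lemma}
\begin{proof}
The exponent of a long fragment exceeds $2^{10}$, so every base is conjugate to some $u\in\mathcal U$. By Lemma~\ref{lem:base}, each $u$ corresponds to at most one base, and we write $E_u$ for the exponents of this base. If $E_u\ne\emptyset$, let $h_u$ be the largest rank of a long fragment with this base. By Lemma~\ref{lem:exponent}, there is a positive integer $t=\Oh(\lambda_{h_u}/|u|)$ such that each $e\in E_u$ is within $t$ of a sum $x+x'$ with $x\ge x'$ from $C_u\cup\{0\}$.

Add to $C_u$ the numbers $1,\ldots,4t$ and all positive numbers $y-t$ with $y\in C_u$. The result is an addition chain. Indeed, if $y>4t$ and $y=y_1+y_2$ with $y_1\ge y_2$ in $C_u$, then $y_1>t$ and $y-t=(y_1-t)+y_2$. Each $e\in E_u$ with $e>4t$ has $x>t$ and equals $(x-t)+x'+d$ for some $d\in[0..2t]$, so it requires at most two more elements. Hence
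\[
\ac(E_u)=\Oh(|C_u|+|E_u|+\lambda_{h_u}/|u|).
\]
The first terms sum to $\Oh(g)$ by Lemma~\ref{lem:chains}. The second terms sum to at most $N$.

For the third terms, fix the middle boundary $m$ of a longest $u$-periodic fragment of $s$. Suppose that $h_u=h$. Then this fragment is longer than $2^{10}\lambda_h$. For each boundary within distance $\lambda_h$ of $m$, its neighbourhood of radius $\alpha_h$ is $u$-periodic and, therefore, occurs in the long fragment of rank $h$. By (a), one of every $|u|$ consecutive such boundaries belongs to $S_h$. Hence $Y_h(m)\ge\lambda_h/|u|\ge1$. It follows that
\[
\frac{\lambda_{h_u}}{|u|}\le\sum_{h\colon\lambda_h\ge|u|}\Big(\frac{|u|}{\lambda_h}\Big)^2Y_h(m)^3 .
\]
By~\eqref{eq:moment}, the right-hand side has expectation $\Oh(1)$. Since $|\mathcal U|=\Oh(g)$ and $\E N=\Oh(g)$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
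Given $G$, choose $H$ as in Section~\ref{sec:count}. By Lemmas~\ref{lem:count} and~\ref{lem:ac}, the expectation of $N+D/\log H$ is $\Oh(g)$, and it remains $\Oh(g)$ after adding $\sum_u\ac(E_u)$ when $G$ is an SLP. Some hierarchy in the support and some $\theta$ make this sum at most its expectation. Let $G^*$ be the corresponding member of the list. Property (iii) holds by this choice. By Lemma~\ref{lem:grammar}, $G^*$ has size $\Oh(g\log H)=\Oh(g\log\log\frac{n}{g})$ and has $\Oh(g)$ power rules. The exponents of the rules that generate phrases of $S_H$ sum to at most $n$. Every other power rule generates a piece, whose length is at most $4\Theta\lambda_H=\Oh(n/g)$. Hence all exponents sum to $\Oh(n)$.
\end{proof}

\end{document}
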